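\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\spa}[1]{\langle #1\rangle}

\begin{document}

\title{Explicit polynomial extractors with few sources}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{\bf Introduction}

Write $\ee_r(u)=\exp(2i\pi ru/p)$, where $p$ is a prime and $r\not\equiv0\pmod p$.
By a classical inequality of Vinogradov, the sum of $\ee_r(ab)$ over $A\times B\subset\F_p^2$ is at most $\sqrt{p|A||B|}$ in modulus. There is thus cancellation as soon as the sum has many more than $p$ terms, and intervals show that this condition is needed. Bourgain \cite{B2} proved that the threshold is the same for the product $x_1\cdots x_m$: for arbitrary sets of size $p^\alpha$ a power of $p$ is saved exactly when $m>1/\alpha$. On the other hand, Weyl's inequality saves a power of $p$ on a single arithmetic progression of length $p^\alpha$, provided the phase has degree larger than $1/\alpha$. One may wonder whether a large degree can also make up for a small number of terms when the sets are arbitrary.

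Say that $F\in\mathbb{Z}[x_1,\dots,x_m]$ \emph{extracts at entropy $\alpha$} if, for some $\gamma>0$,
\begin{equation}\label{goal}
\Big|\sum_{a_1\in A_1,\dots,a_m\in A_m}\ee_r\big(F(a_1,\dots,a_m)\big)\Big|\le p^{-\gamma}|A_1|\cdots|A_m|
\end{equation}
for all large primes $p$, all $r\in\F_p^\times$ and all sets $A_i\subset\F_p$ with $|A_i|\ge p^\alpha$. The sum may have as few as $p^{m\alpha}$ terms.

Bourgain \cite{B1} showed that $xy+x^2y^2$ extracts at some entropy below $1/2$. Hegyv\'ari and Hennecart \cite{HH} obtained the same conclusion for a family of polynomials in three variables, and noted that the $3$-source extractors of \cite{BKSSW}, which work at any positive entropy, do not save a power of $p$. Recently Lewko \cite{L1} deduced from his sharp incidence theorem that Bourgain's polynomial works at every entropy above $1/3$. To our knowledge, $m\alpha>2/3$ in all published instances of \eqref{goal}, so that the number of variables is at least of order $1/\alpha$. More is known in other settings. Li \cite{Li} has just constructed $2$-source extractors on bit strings with exponentially small error at every positive entropy, and Lewko \cite{L2} has obtained algebraic ones over extension fields. These results do not bound the sums \eqref{goal}.

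We shall exhibit, for every small $\alpha>0$, a polynomial that extracts at entropy $\alpha$ and has only
$$
m\ll\log(1/\alpha)\,\big(\log\log(1/\alpha)\big)^3
$$
variables (Theorem \ref{main} in section \ref{s5}). In other words, the entropy reached with $m$ sources drops from the order $1/m$ to $\exp(-cm/\log^3m)$. In particular, for every $\varepsilon>0$ there is a fixed polynomial whose exponential sums over arbitrary Cartesian products of equal-sized sets exhibit a power saving although they have only $p^\varepsilon$ terms. We do not reach a number of variables independent of $\alpha$, and our $\gamma$ is not explicit.

No incidence bound is used. The main step, carried out in section \ref{s3}, shows that an approximate additive subgroup of $\F_p$, neither too small nor too large, cannot be almost invariant under all of $z,z^2,z^4,\dots,z^{2^{n-1}}$ for $p^\alpha$ values of $z$, once $n$ is large in terms of $\alpha$. In section \ref{s4} this is turned into statements on expansion. Some additive consequences are collected in the last section.

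\section{\bf Dimension inequalities in a pseudofinite field}\label{s2}

Fix primes $p_\omega\to\infty$ ($\omega\in\mathbb{N}$) and a non-principal ultrafilter on $\mathbb{N}$. The ultraproduct $\F$ of the fields $\F_{p_\omega}$ is a field of characteristic zero. We usually omit the index $\omega$. Limits, $o(1)$ terms and assertions about finite objects are then understood along the ultrafilter.

An \emph{internal} set $S\subset\F^d$ is an ultraproduct of subsets of $\F_p^d$. When $S$ is non-empty, its coarse dimension (see \cite{Hr}) is
$$
\delta(S)=\lim\frac{\log|S|}{\log p}\in[0,d].
$$
Recall that an internal set covered by countably many internal sets is covered by finitely many of them.

\begin{defi}
A \emph{space} is a $\Q$-linear subspace $X$ of some $\F^d$ which is a countable union of internal sets. We put
$$
\dim X=\sup\{\delta(S)\,:\,S\subset X \text{ internal and non-empty}\}.
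$$
\end{defi}

If $X$ is the increasing union of internal sets $S_j$, then $\dim X=\sup_j\delta(S_j)$. Sums, intersections and Cartesian products of two spaces are spaces, and so are images and preimages of spaces under $\F$-linear maps. Moreover $\dim(X\times X')=\dim X+\dim X'$.

\begin{lemma}\label{rank}
Let $X\subset\F^d$ and $V\subset\F^{d'}$ be spaces, and let $\phi:\F^d\to\F^{d'}$ be $\F$-linear. Then
$$
\dim\{x\in X:\phi(x)\in V\}=\dim X+\dim V-\dim(\phi(X)+V).
$$
\end{lemma}

\begin{proof}
Suppose first that $V=0$. For non-empty internal sets $S\subset X$ and $S'\subset X\cap\ker\phi$ we have
$$
|S|\le|\phi(S)|\,|(S-S)\cap\ker\phi|,\qquad |S+S'|\ge|\phi(S)|\,|S'|.
$$
Every internal subset of $\phi(X)$ lies in some $\phi(S)$, so the formula follows on taking suprema. For general $V$, apply this case to the map $(x,v)\mapsto\phi(x)-v$ on $X\times V$, and then to the projection of its kernel on $X$, which is injective.
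\end{proof}

In particular $\dim(cX)=\dim X$ for $c\in\F^\times$, and
\begin{equation}\label{modular}
\dim(X+X')+\dim(X\cap X')=\dim X+\dim X'.
\end{equation}
Hence, inside a given space, the codimension of a finite intersection is at most the sum of the codimensions.

We write $\spa{S}$ for the $\Q$-span of $S\subset\F$, $S^t$ for the set of products of $t$ elements of $S$, and $NS$ for the $N$-fold sumset when $N\in\mathbb N$. If $S$ is internal and non-empty, then $\spa S$ is a space and
\begin{equation}\label{span}
\dim\spa S=\sup_N\delta(NS-NS).
\end{equation}
Indeed $\spa{S-S}$ is an increasing union of rational dilates of sets $NS-NS$, and $\spa S$ is obtained by adding a countable space, which has dimension $0$.

For a space $Y\subset\F$ and a set $C\subset\F$, let $CY$ be the $\Q$-span of the products $cy$. It is a space if $C$ is finite or spans a finite-dimensional $\Q$-vector space. For two spaces $X,Y\subset\F$ we measure the expansion of $Y$ under $X$ by
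$$
D_X(Y)=\sup\{\dim(CY)\,:\,C\subset X\text{ finite}\}.
$$

The next lemma is an approximate form of Petridis' argument \cite{P}, which was carried over to field extensions by Lecouvey \cite{Lec}.

\begin{lemma}\label{petridis}
Assume that $D_X(Y)<K\dim Y$, and let $N\ge1$. There is a space $Y'\subset Y$ such that
$$
D_X(CY')<K\dim(CY')
$$
for every set $C\subset\F^\times$ with $1\le|C|\le N$.
\end{lemma}

\begin{proof}
Put $\psi(V)=K\dim V-D_X(V)$, so that $\psi(cV)=\psi(V)$ for $c\ne0$. For finite $C\subset X$ we have $C(V+V')=CV+CV'$ and $C(V\cap V')\subset CV\cap CV'$. Using \eqref{modular} and letting $C$ increase, we get
$$
\psi(V+V')+\psi(V\cap V')\ge\psi(V)+\psi(V').
$$
Let $\Psi>0$ be the supremum of $\psi$ over the spaces contained in $Y$, and choose such a space $Y'$ with $\psi(Y')>(1-1/N)\Psi$. For any space $V$ and any $c\neq0$,
$$
\psi(V+cY')\ge\psi(V)+\psi(Y')-\psi(c^{-1}V\cap Y')>\psi(V)-\Psi/N.
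$$
By induction on $|C|$, we obtain $\psi(CY')>(1-|C|/N)\Psi\ge0$.
\end{proof}

Flanders \cite{Fl} observed that in a linear space of matrices over a large field, every member sends the kernel of a member of maximal rank into its image. We need a version of this for real-valued dimensions, where minors are not available. It provides a common denominator for a whole vector space of multipliers.

\begin{lemma}\label{flanders}
Let $X\subset\F$ be a space, and let $E\subset\F$ be a finite-dimensional $\Q$-vector space containing $1$. If $\dim(EX)<2\dim X$, then $cE\subset\spa{X^2}$ for some $c\in\F^\times$.
\end{lemma}

\begin{proof}
Let $\xi=\dim X$. For $e\in E$ put
$$
X(e)=\{x\in X:ex\in X\},\qquad d(e)=\dim(X+eX)-\xi.
$$
By Lemma \ref{rank}, $\dim X(e)=\xi-d(e)$. By assumption $d^*:=\sup_{e\in E}d(e)<\xi$. We claim that for all $e_0,e\in E$ the space
$$
X(e_0,e)=\{x\in X(e_0)\,:\,ex\in X+e_0X\}
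$$
has dimension at least $\xi-d^*$.

Let $N\ge1$. Consider the polynomials $f(T)=\sum_{0\le j<N}x_jT^j$ with all $x_j\in X$. They form a space of dimension $N\xi$ in $\F^N$. Let $\mathcal N$ consist of those $f$ for which $(e_0+eT)f(T)$ also has all its coefficients in $X$. By Lagrange interpolation over $\Q$, this holds if and only if $f(i)\in X(e_0+ie)$ for $i=0,1,\dots,N$. By Lemma \ref{rank}, each of these conditions has codimension at most $d^*$. Thus
$$
\dim\mathcal N\ge N\xi-(N+1)d^*.
$$
Suppose now that $f\in\mathcal N$ and $x_0=\dots=x_{j-1}=0$. The coefficients of $T^j$ and $T^{j+1}$ in $(e_0+eT)f(T)$ are $e_0x_j$ and $ex_j+e_0x_{j+1}$, where $x_N=0$. Hence $x_j\in X(e_0,e)$. Applying Lemma \ref{rank} successively to the maps $f\mapsto x_j$, we find that
$$
\dim\mathcal N\le N\dim X(e_0,e).
$$
The claim follows on letting $N\to\infty$.

Take a basis $e_1,\dots,e_\kappa$ of $E$, and choose $e_0$ with $\kappa(d^*-d(e_0))<\xi-d^*$. Each $X(e_0,e_i)$ has codimension at most $d^*-d(e_0)$ in $X(e_0)$, so their intersection has positive dimension. Let $x$ be a non-zero element of it. Then $x\in X$, $e_0x\in X$ and $xE\subset X+e_0X$. Therefore
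$$
x^2E\subset xX+(e_0x)X\subset\spa{X^2}.\qedhere
$$
\end{proof}

Finally we recall two elementary devices from \cite{BKT} and \cite{GK}. For a subset $A$ of a field, let $A^{(0)}=A$, and let $A^{(d+1)}$ consist of $A^{(d)}$ together with all sums, differences, products and quotients of two of its elements.

\begin{lemma}\label{elem}
Let $A\subset\F_p$ with $|A|\ge2$.

{\rm(i)} Either $A^{(4)}=\F_p$ or $|A^{(4)}|\ge|A|^2$.

{\rm(ii)} There is $x\in\F_p^\times$ such that $|A+xA|\ge\frac12\min\{|A|^2,p-1\}$.
\end{lemma}

\begin{proof}
(i) Let $R\subset A^{(2)}$ be the set of quotients $(a_1-a_2)/(a_3-a_4)$ with $a_i\in A$ and $a_3\ne a_4$. If $R\ne\F_p$, there is $u\in R$ with $u+1\notin R$. The $|A|^2$ elements $a+(u+1)a'=(a+a')+ua'$ are then distinct, and they lie in $A^{(4)}$.

(ii) On average over $x\ne0$, the equation $a_1+xa_2=a_3+xa_4$ has at most $|A|^2+|A|^4/(p-1)$ solutions. The Cauchy-Schwarz inequality concludes.
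\end{proof}

\section{\bf Expansion under repeated squares}\label{s3}

From now on $I\ge2$ is an integer and $\alpha=2^{-I}$. Let $b$ be the least positive integer with $2^b\ge(2b+2)I$, and put
$$
L=2^b,\qquad t=2b+2,\qquad J=4I+4.
$$
Let $n=2^q$ be the least power of two with $n\ge2b(J+1)$. Then
\begin{equation}\label{param}
t\ge4,\qquad tI\le L\ll I\log I,\qquad n\ll I\log I,\qquad q\ll\log I.
\end{equation}

Multiplying a space by a set of coarse dimension $\alpha$ may raise its dimension by no more than $\alpha$, as intervals show. We prove that the gain is far larger if repeated squares of the multipliers are allowed as well.

\begin{thm}\label{growth}
Let $X\subset\F$ be a space and $W\subset\F$ an internal set, with $\dim X\ge\alpha$ and $\delta(W)\ge\alpha$. Assume that $w^{2^l}$ is a quotient of two elements of $X$ for all $w\in W$ and $0\le l<n$. Then every space $Y\subset\F$ with $\dim Y\ge\alpha$ satisfies
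$$
D_X(Y)\ge(\dim Y)^{1-1/(4L)}.
$$
\end{thm}

For $x\in\F$ let $P_k(x)=\spa{1,x,\dots,x^k}$. With respect to a non-zero space $X$, we call $x$
\begin{itemize}
\item \emph{$k$-good} if $\dim(P_k(x)X)<2\dim X$;
\item \emph{$k$-tame} if $cP_k(x)\subset\spa{X^t}$ for some $c\in\F^\times$.
\end{itemize}
Both properties persist when $k$ is decreased. In the second one it is enough to have an inclusion in $\spa{X^{t'}}$ with $t'\le t$, since one may multiply by a power of a non-zero element of $X$. We say that $X$ is \emph{stable} if, for every $k\ge1$, each $Lk$-tame element is $k$-good.

Both notions are substitutes for $x$ having small height. Lemma \ref{flanders} will show that a field operation on good elements produces a tame one. If $X$ is stable, goodness can thus be propagated from $W$ to the whole field. If it is not, the following lemma doubles its dimension at little cost.

\begin{lemma}\label{step}
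Let $X,Y\subset\F$ be spaces with $\dim X>0$, and let $K\ge1$ satisfy $D_X(Y)<K\dim Y$. If $X$ is not stable, there are spaces $\widetilde X\supset X$ and $\widetilde Y$ in $\F$ such that
$$
\dim\widetilde X\ge2\dim X,\qquad \dim\widetilde Y\le K^t\dim Y,\qquad
D_{\widetilde X}(\widetilde Y)<K^{1+1/I}\dim\widetilde Y.
$$
\end{lemma}

\begin{proof}
Let $x$ be $Lk$-tame and not $k$-good. Then $x\ne0$, and $\widetilde X=P_k(x)X$ contains $X$ and has at least twice its dimension. Since $P_{Lk}(x)$ is finite-dimensional over $\Q$, there are $c\ne0$ and a finite set $C\subset X\smallsetminus\{0\}$ with $cP_{Lk}(x)\subset\spa{C^t}$.

Take $Y'\subset Y$ from Lemma \ref{petridis}, with $N=\max\{|C|^t,Lk+1\}$. In particular $\dim Y'>0$. With $C^0=\{1\}$, we have
$$
\dim(C^{j+1}Y')\le D_X(C^jY')<K\dim(C^jY')\qquad(0\le j<t).
$$
Hence the spaces $Y_j=P_{jk}(x)Y'$, $0\le j\le L$, satisfy
$$
\dim Y_L\le\dim(C^tY')\le K^t\dim Y_0 .
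$$
There is therefore $j<L$ with
$$
\dim Y_{j+1}\le K^{t/L}\dim Y_j\le K^{1/I}\dim Y_j.
$$
Put $\widetilde Y=Y_j$. It lies in $Y_L$, so its dimension is at most $K^t\dim Y$.

Any finite subset of $\widetilde X$ lies in the span of the elements $x^iu$ with $0\le i\le k$ and $u$ in some finite subset of $X$. As $P_k(x)Y_j=Y_{j+1}$, this gives $D_{\widetilde X}(Y_j)\le D_X(Y_{j+1})$. By the choice of $Y'$, applied to the set $\{1,x,\dots,x^{(j+1)k}\}$, we have
$$
D_X(Y_{j+1})<K\dim Y_{j+1}\le K^{1+1/I}\dim Y_j.\qedhere
$$
\end{proof}

\begin{lemma}\label{stable}
Let $X$ and $W$ be as in Theorem \ref{growth}. If $X$ is stable, then every element of $\F$ is a quotient of two elements of $X$.
\end{lemma}

\begin{proof}
We first show that every $w\in W$ is $L^J$-good. Put $u_j=w^{L^{2j}}$ for $0\le j\le J$. If $0\le l<2b$, then $2bj+l<n$, so $u_j^{2^l}=w^{2^{2bj+l}}$ is a quotient of two elements of $X$. Thus a non-zero multiple of $\spa{1,u_j^{2^l}}$ lies in $X$. Multiplying these $2b$ inclusions and using binary expansions, we find $c_j\ne0$ with
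\begin{equation}\label{digits}
c_jP_{L^2-1}(u_j)\subset\spa{X^{2b}}.
\end{equation}
In particular $u_J$ is $L$-tame, hence $1$-good.

Suppose that $u_{j+1}=u_j^{L^2}$ is $k$-good. By Lemma \ref{flanders}, $cP_k(u_{j+1})\subset\spa{X^2}$ for some $c\ne0$. Every power $u_j^i$ with $0\le i\le L^2k$ has the form $u_{j+1}^{i'}u_j^{i''}$ with $0\le i'\le k$ and $0\le i''<L^2$. By \eqref{digits} and $t=2b+2$, the element $u_j$ is $L^2k$-tame, hence $Lk$-good. Descending from $j=J$, we conclude that $w=u_0$ is $L^J$-good.

Next let $x$ and $y$ be $Lk$-good, where $k\ge1$. The span of the products $x^iy^j$ with $0\le i,j\le Lk$ contains $P_{Lk}(x\pm y)$ and $P_{Lk}(xy)$, and also $y^{Lk}P_{Lk}(x/y)$ if $y\ne0$. By Lemma \ref{flanders}, a non-zero multiple of this span lies in $\spa{X^4}$. So $x\pm y$, $xy$ and $x/y$ are $Lk$-tame, hence $k$-good. By induction, every element of $W^{(d)}$ is $L^{J-d}$-good for $0\le d\le J$.

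Now $W^{(J)}=\F$. Otherwise $I+1$ applications of Lemma \ref{elem}(i) would give $\delta(W^{(J)})\ge2^{I+1}\alpha=2$. Thus every $x\in\F^\times$ satisfies $\dim(X+xX)<2\dim X$, and $X\cap xX\ne0$ by \eqref{modular}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}]
Put $\sigma=\dim Y$ and $K=\sigma^{-1/(4L)}\ge1$. Assume for a contradiction that $D_X(Y)<K\sigma$.

We apply Lemma \ref{step} repeatedly, as long as the first space is not stable. Its dimension starts at $2^{-I}$ or more, at least doubles at each step, and cannot exceed $1$. So there are at most $I$ steps. After $i\le I$ steps the constant $K$ has become $K^{(1+1/I)^i}\le K^3$. We end with a stable space $X_*\supset X$ and a space $Y_*$ such that
$$
D_{X_*}(Y_*)<K^3\dim Y_*,\qquad \dim Y_*\le K^{3tI}\sigma\le K^{3L}\sigma.
$$
Since $K^3\le2^{3I/(4L)}\le2$ and $K^{3L+3}\sigma\le K^{4L}\sigma=1$, we get
\begin{equation}\label{contra}
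D_{X_*}(Y_*)<\min\{2\dim Y_*,1\}.
\end{equation}

Lemma \ref{stable} applies to $X_*$ and $W$. So any $x\in\F^\times$ can be written $u/v$ with $u,v\in X_*$, and then
$$
\dim(Y_*+xY_*)=\dim(vY_*+uY_*)\le D_{X_*}(Y_*).
$$
For every internal $S\subset Y_*$ with $\delta(S)>0$, Lemma \ref{elem}(ii) provides $x\in\F^\times$ with $\delta(S+xS)\ge\min\{2\delta(S),1\}$. Taking the supremum over $S$ contradicts \eqref{contra}.
\end{proof}

\section{\bf Further results on expansion}\label{s4}

We first restate Theorem \ref{growth} for the two-variable maps $yz^{2^l}$ on $\F_p$.

\begin{prop}\label{finite}
Let $\alpha\le\beta<1$ and $\varepsilon>0$. There is an integer $s$ with the following property. If $p$ is large and $B,Z\subset\F_p$ satisfy $|B|\ge p^\beta$ and $|Z|\ge p^\alpha$, then the set $E=\{yz^{2^l}:y\in B,\ z\in Z,\ 0\le l<n\}$ satisfies
$$
|sE-sE|\ge p^{\beta'-\varepsilon},\qquad\text{where }\beta'=\beta^{1-1/(4L)}.
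$$
\end{prop}

\begin{proof}
Otherwise take, for each $\omega$, a counterexample with $s=\omega$ and $p_\omega\ge\omega$. By \eqref{span}, $\dim\spa E\le\beta'-\varepsilon$. Let $X$ be spanned by the elements $z^{2^l}$, let $Y=\spa B$, and let $W=z_0^{-1}Z$ for some non-zero $z_0\in Z$. Then $D_X(Y)\le\dim\spa E$, against Theorem \ref{growth}.
\end{proof}

For fixed $\beta$, the gain $\beta'-\beta$ is $\gg1/(I\log I)$. With the products $yz$ alone it can be as small as $2^{-I}$.

For exponential sums we need a version for measures, and a single polynomial in place of $n$ monomials. As in \cite{B2} and \cite{L2}, the passage from measures to sets rests on the Balog-Szemer\'edi-Gowers theorem. We use it in the following form (see also \cite[Chapter 4]{T}), where $\|\nu\|^2=\sum_x\nu(x)^2$.

\begin{prop}[Bourgain-Gamburd \cite{BG}]\label{bsg}
There is an absolute constant $C_0$ with the following property. Let $\nu$ be a symmetric probability measure on $\F_p$, let $R\ge2$, and assume that $\|\nu*\nu\|\ge\|\nu\|/R$. Then there is a set $H\subset\F_p$ with
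$$
|H|\le R^{C_0}\|\nu\|^{-2},\qquad|H+H|\le R^{C_0}|H|,\qquad\nu(H)\ge R^{-C_0}.
$$
\end{prop}

By a \emph{random variable} $U$ we now mean a sequence of random variables with values in $\F_{p_\omega}$. Let $\mu$ be its law, and let $\nu_s$ be the law of $U_1+\dots+U_s-U_{s+1}-\dots-U_{2s}$, where the $U_i$ are independent copies of $U$. The numbers
$$
\rho_s(U)=\lim\frac{\log\|\nu_s\|^{-2}}{\log p}\in[0,1]
$$
do not decrease with $s$. We put $\rho(U)=\sup_s\rho_s(U)$. A space $V$ is said to \emph{capture} $U$ if it contains an internal set $S$ with $\PP(U\in S)=p^{-o(1)}$.

\begin{lemma}\label{capture}
Every space capturing $U$ has dimension at least $\rho(U)$, and one of them has dimension exactly $\rho(U)$.
\end{lemma}

\begin{proof}
If $S\subset V$ and $\mu(S)=p^{-o(1)}$, then $\nu_s(sS-sS)=p^{-o(1)}$. By the Cauchy-Schwarz inequality, $\rho_s(U)\le\delta(sS-sS)\le\dim V$.

For the second assertion write $\rho=\rho(U)$. Given $\varepsilon>0$, choose $s$ with $\rho_s(U)>\rho-\varepsilon$. Then $\|\nu_s*\nu_s\|\ge p^{-\varepsilon}\|\nu_s\|$ and $\|\nu_s\|^{-2}\le p^{\rho+\varepsilon}$. Apply Proposition \ref{bsg} with $R=p^\varepsilon$. As $\nu_s$ is an average of translates of $\mu$, some translate of the resulting set has $\mu$-measure at least $p^{-C_0\varepsilon}$. Hence, for each fixed $j$, the indices $\omega$ for which there is a set $H$ with
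$$
|H|\le p^{\rho+1/j},\qquad|H+H|\le p^{1/j}|H|,\qquad\mu(H)\ge p^{-1/j}
$$
form a member of the ultrafilter. For each $\omega$, choose such a set with $j\le\omega$ as large as possible ($H=\F_p$ serves for $j=1$). We obtain an internal set $H$ with $\delta(H+H)=\delta(H)\le\rho$ and $\mu(H)=p^{-o(1)}$. The Pl\"unnecke-Ruzsa inequality (see \cite{P})
$$
|NH-NH|\le(|H+H|/|H|)^{2N}|H|
$$
and \eqref{span} show that $\dim\spa H\le\rho$.
\end{proof}

For $0\le l<n=2^q$, let $l_1,\dots,l_q\in\{0,1\}$ be the binary digits of $l$. We consider the polynomial in the $2q+1$ variables $z$ and $\mathbf x=(x_{i,j})_{1\le i\le q,\ j\in\{0,1\}}$ given by
\begin{equation}\label{block}
g(z,\mathbf x)=\sum_{l=0}^{n-1}x_{1,l_1}x_{2,l_2}\cdots x_{q,l_q}\,z^{2^l}.
\end{equation}

\begin{prop}\label{blockgrowth}
For each $\omega$, let $\Omega\subset\F_p^{2q+1}$ be a Cartesian product of sets of size at least $p^\alpha$, and let $\mathbf a$ be uniform on $\Omega$. If $U$ is independent of $\mathbf a$ and $\rho(U)\ge\alpha$, then
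$$
\rho\big(g(\mathbf a)U\big)\ge\rho(U)^{1-1/(4L)}.
$$
\end{prop}

\begin{proof}
By Lemma \ref{capture}, there are a space $V$ of dimension $\rho(g(\mathbf a)U)$ and an internal set $S\subset V$ such that $\eta:=\PP(g(\mathbf a)U\in S)=p^{-o(1)}$. Let
$$
B_0=\{u\,:\,\PP(g(\mathbf a)u\in S)\ge\eta/2\},
$$
so that $\PP(U\in B_0)\ge\eta/2$. Let $U_0$ be $U$ conditioned to lie in $B_0$. By Lemma \ref{capture} again, we may choose a space $Y$ of least dimension among those capturing $U_0$. It contains an internal set $B\subset B_0$ with $\PP(U_0\in B)=p^{-o(1)}$. Then $Y$ also captures $U$, whence
\begin{equation}\label{dimY}
\dim Y\ge\rho(U)\ge\alpha.
\end{equation}
Since $B\subset B_0$, the internal set
$$
G=\{\mathbf v\in\Omega\,:\,\PP(g(\mathbf v)U\in S\mid U\in B)\ge\eta/4\}
$$
has density at least $\eta/4$ in $\Omega$.

For $x\in\F$ put $Y_x=\{y\in Y:xy\in V\}$, and let
$$
M=\{x\in\F\,:\,\dim Y_x=\dim Y\}.
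$$
By \eqref{modular}, $M$ is a $\Q$-vector space. If $\mathbf v\in G$, then $Y_{g(\mathbf v)}$ contains the internal set $\{u\in B:g(\mathbf v)u\in S\}$, and so captures $U_0$. The minimality of $\dim Y$ gives $g(G)\subset M$. Furthermore Lemma \ref{rank} shows that $V\cap xY$ has codimension $0$ in $xY$ for every $x\in M$. By \eqref{modular}, adding $xY$ to a space containing $V$ does not change its dimension. Consequently
\begin{equation}\label{DXV}
D_X(Y)\le\dim V\quad\text{for every space }X\subset M.
\end{equation}

It remains to find in $M$ a space to which Theorem \ref{growth} applies. Consider the triples $(z,\mathbf x',\mathbf x'')$ with $(z,\mathbf x')\in\Omega$ and $(z,\mathbf x'')\in\Omega$. Call such a triple \emph{full} if $(z,\mathbf x)\in G$ whenever $x_{i,j}\in\{x'_{i,j},x''_{i,j}\}$ for all $i,j$. By one application of the Cauchy-Schwarz inequality for each of the $2q$ variables $x_{i,j}$, the proportion of full triples is at least $(\eta/4)^{4^q}=p^{-o(1)}$. The triples with $z=0$, or with $x'_{i,j}=x''_{i,j}$ for some $(i,j)$, have proportion at most $(2q+1)p^{-\alpha}$. We can therefore fix $\mathbf x'$ and $\mathbf x''$, differing in every coordinate, such that the internal set $Z$ of those $z\ne0$ for which $(z,\mathbf x',\mathbf x'')$ is full has $\delta(Z)\ge\alpha$.

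Let $z\in Z$ and $0\le l<n$. Take the iterated difference of $g(z,\mathbf x)$ in the $q$ variables $x_{1,l_1},\dots,x_{q,l_q}$, between their values in $\mathbf x'$ and in $\mathbf x''$, keeping the other coordinates as in $\mathbf x'$. Every term of \eqref{block} other than the $l$-th misses one of these variables and disappears. The difference is a signed sum of elements of $g(G)$, so
$$
c_lz^{2^l}\in M,\qquad\text{where }c_l=\prod_{i=1}^q(x''_{i,l_i}-x'_{i,l_i})\ne0.
$$
Let $X\subset M$ be the space spanned by all these elements, and let $W=z_0^{-1}Z$ for some $z_0\in Z$. Then $\dim X\ge\delta(c_0Z)\ge\alpha$, and $(z/z_0)^{2^l}$ is the quotient of $c_lz^{2^l}$ by $c_lz_0^{2^l}$. Theorem \ref{growth}, together with \eqref{DXV} and \eqref{dimY}, yields
$$
\dim V\ge D_X(Y)\ge\rho(U)^{1-1/(4L)}.\qedhere
$$
\end{proof}

\section{\bf A family of extractors with few sources}\label{s5}

We use the terminology of \cite{HH}. A family of maps $f_p:\F_p^m\to\{-1,1\}$ is an \emph{$m$-source extractor} with \emph{entropy} at most $\alpha<1$ if the mean of $f_p$ over $A_1\times\dots\times A_m$ tends to $0$ with $1/p$ whenever all $|A_i|\ge p^\alpha$. It has \emph{exponential distribution} if this mean is $O(p^{-\gamma})$ for some $\gamma>0$. Such extractors are obtained from polynomials satisfying \eqref{goal}.

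We keep the parameters of section \ref{s3}, so that $\alpha=2^{-I}$. An arbitrary small entropy is dealt with by rounding it down to a power of two. Let $h=\lfloor4L\ln I\rfloor+2$, and let
\begin{equation}\label{poly}
F=\prod_{j=1}^{2h}g(z_j,\mathbf x_j)
\end{equation}
be the product of $2h$ copies of \eqref{block} in disjoint sets of variables. By \eqref{param}, the number of variables is
$$
m=2h(2q+1)\ll I(\log I)^3.
$$

\begin{thm}\label{main}
The polynomial \eqref{poly} extracts at entropy $\alpha$. That is, there are $\gamma>0$ and $p_0$, depending only on $\alpha$, such that for every prime $p\ge p_0$ and all sets $A_1,\dots,A_m\subset\F_p$ with $|A_i|\ge p^\alpha$,
$$
\max_{r\in\F_p^\times}\Big|\sum_{a_1\in A_1,\dots,a_m\in A_m}\ee_r\big(F(a_1,\dots,a_m)\big)\Big|\le p^{-\gamma}|A_1|\cdots|A_m|.
$$
The bound remains true if the summand is multiplied by $\theta\theta'$, where $\theta$ and $\theta'$ are any functions of modulus at most $1$ of the variables of the first $h$ and of the last $h$ factors respectively.
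\end{thm}

\begin{proof}
Assume the contrary. For each $\omega$ there are then a prime $p=p_\omega\ge\omega$, sets $A_i$, weights $\theta,\theta'$ and $r\ne0$ such that
$$
\Sigma:=\big|\mathbb E\,\theta\theta'\ee_r(UU')\big|>p^{-1/\omega}.
$$
Here the variables are independent and uniform on the sets $A_i$, and $U$ and $U'$ are the products of the first $h$ and of the last $h$ factors in \eqref{poly}. We form the ultraproduct along these primes, so that $\Sigma=p^{-o(1)}$.

Let $\Pi_j$ be the product of the first $j$ factors. By the Schwartz-Zippel lemma, $\Pi_1$ takes any given value with probability at most $(\deg g)p^{-\alpha}$. Hence $\rho(\Pi_1)\ge\alpha$. Applying Proposition \ref{blockgrowth} $h-1$ times, we get
$$
\log_2\frac1{\rho(\Pi_h)}\le I\Big(1-\frac1{4L}\Big)^{h-1}\le I\exp\Big(-\frac{h-1}{4L}\Big)<1.
$$
Thus $\rho(U)>1/2$, and likewise $\rho(U')>1/2$. Fix $s$ with
\begin{equation}\label{half}
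\rho_s(U)+\rho_s(U')>1.
\end{equation}

Let $\nu_s$ and $\nu'_s$ be the measures attached to $U$ and $U'$ in section \ref{s4}, and put $\Phi(v)=\mathbb E\,\ee_r(Uv)$. By H\"older's inequality, followed by an expansion of the $2s$-th power,
$$
\Sigma^{2s}\le\sum_u\PP(U=u)\big|\mathbb E\,\theta'\ee_r(uU')\big|^{2s}\le\sum_v\nu'_s(v)|\Phi(v)|.
$$
A second application of H\"older's inequality gives
$$
\Sigma^{4s^2}\le\sum_v\nu'_s(v)|\Phi(v)|^{2s}=\sum_{u,v}\nu_s(u)\nu'_s(v)\ee_r(uv)\le\sqrt p\,\|\nu_s\|\,\|\nu'_s\|,
$$
the last step by the Cauchy-Schwarz inequality and Parseval's identity. The right-hand side is
$$
p^{(1-\rho_s(U)-\rho_s(U'))/2+o(1)}.
$$
By \eqref{half}, this is incompatible with $\Sigma=p^{-o(1)}$.
\end{proof}

\begin{cor}\label{extr}
There is an absolute constant $c>0$ such that, for every large $m$, an explicit polynomial $F\in\mathbb Z[x_1,\dots,x_m]$ makes $\mathrm{sgn}\sin\frac{2\pi F}p$ an $m$-source extractor with exponential distribution and entropy at most
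$$
\exp\big(-cm/(\log m)^3\big).
$$
Here we let $\mathrm{sgn}\,0=1$.
\end{cor}

\begin{proof}
We may choose $I\gg m/(\log m)^3$ such that \eqref{poly} has at most $m$ variables. The remaining variables are left unused. The Fourier coefficients of the indicator function of an interval $\mathcal J\subset\F_p$ have moduli summing to $O(\log p)$. So Theorem \ref{main} gives
\begin{equation}\label{disc}
\frac{|\{\mathbf a\in A_1\times\dots\times A_m:F(\mathbf a)\in\mathcal J\}|}{|A_1|\cdots|A_m|}=\frac{|\mathcal J|}p+O(p^{-\gamma}\log p).
\end{equation}
It suffices to take $\mathcal J=[0,(p-1)/2]$.
\end{proof}

\section{\bf Concluding remarks}

1. A large degree cannot be avoided. If $\alpha\deg F<1$ and each $A_i$ is the interval $[1,\lceil p^\alpha\rceil]$, then $F$ takes only values of size $o(p)$, and there is no cancellation for $r=1$. In particular, a polynomial of degree at most $d$ in each variable needs at least $1/(d\alpha)$ variables. The degree of \eqref{poly} is $2h(2^{n-1}+q)$, which is $(1/\alpha)^{O(\log\log(1/\alpha))}$ as $\alpha\to0$.

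2. S\'ark\"ozy \cite{S} studied the equation $a+b=cd$ with unknowns in prescribed sets. In \cite{HH} the product $cd$ is replaced by other functions of two unknowns, which range over sets of size $p^{1/2-\delta}$. Since $m\alpha\to0$ in Theorem \ref{main}, the whole right-hand side may now range over only $p^\varepsilon$ tuples.

\begin{prop}
Let $F$, $\gamma$, $p$ and $A_1,\dots,A_m$ be as in Theorem \ref{main}. If $A,B\subset\F_p$ satisfy $|A||B|>p^{2-2\gamma}$, then the equation
$$
a+b=F(a_1,\dots,a_m)
$$
has a solution with $a\in A$, $b\in B$ and $a_i\in A_i$.
\end{prop}

\begin{proof}
Let $N$ be the number of solutions. Orthogonality, the Cauchy-Schwarz inequality and Parseval's identity give
$$
\Big|\frac N{|A_1|\cdots|A_m|}-\frac{|A||B|}p\Big|\le p^{-\gamma}\sqrt{|A||B|}<\frac{|A||B|}p.\qedhere
$$
\end{proof}

3. The set $F(A_1,\dots,A_m)$ may have no more than about $p^{m\alpha}$ elements. It is nevertheless well spaced, and it is an additive basis of bounded order.

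\begin{cor}
In the setting of Theorem \ref{main}, and for $p$ large, the set $F(A_1,\dots,A_m)$ meets every interval of length at least $p^{1-\gamma/2}$. If $s\ge1/\gamma$, every element of $\F_p$ is a sum of $s$ of its elements.
\end{cor}

\begin{proof}
The first assertion follows from \eqref{disc}. For the second, a sum of $s$ independent values of $F$ takes any prescribed value with probability at least $p^{-1}(1-(p-1)p^{-s\gamma})>0$.
\end{proof}

4. The compactness argument gives no value for $\gamma(\alpha)$. Also, each factor in \eqref{poly} is only shown to multiply $\rho$ by a bounded amount, so this argument cannot bring the number of variables below the order $\log(1/\alpha)$. We do not know whether integer polynomials in two or three variables, or in any bounded number of variables, can extract at arbitrarily small entropy.

\end{document}
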